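# Transfer of minimax and adaptive risk bounds between the Gaussian sequence model and sampling models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every estimator in the Gaussian sequence model can be converted, by one explicit linear operation, into an estimator based on an i.i.d. sample whose quadratic risk is at most twice as large at each value of the parameter. Only a bound on the second moments of the observations is used. For densities with values in $[b,B]$ we also give a conversion in the opposite direction. Hence, for every class of such densities and every functional, the minimax and adaptive risks from $n$ observations lie between the white noise risk at noise variance $b/n$ and twice the white noise risk at noise variance $B/n$. No smoothness is required, and the result holds in situations where the Le Cam deficiency is close to one. As an application, the optimal adaptive rate for the sum of a sparse vector in $\mathbb R^d$ remains attainable under arbitrary unknown noise with bounded variance once each coordinate is observed of order $\log d$ times. Fewer replicates do not suffice.

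## 1. Introduction

Let $J$ be $\{1,\dots,d\}$ or $\mathbb N$. In the Gaussian sequence model one observes

$$y_j=\theta_j+\varepsilon\xi_j,\qquad j\in J,\tag{1}$$

where $\theta\in\ell^2(J)$ is unknown, $\varepsilon>0$, and the $\xi_j$ are independent standard normal variables. We write $\mathbf P_\theta$ and $\mathbf E_\theta$ for the law of $y$ and the corresponding expectation. The target is $T(\theta)$, where $T$ maps a class $\Theta$ into a separable Hilbert space $\mathbb K$. Given a weight $w>0$ on $\Theta$, set

$$R(\varepsilon^2)=\inf_{\varphi}\,\sup_{\theta\in\Theta}\,w(\theta)\,\mathbf E_\theta\|\varphi(y)-T(\theta)\|^2 .\tag{2}$$

For $w\equiv1$ this is the minimax risk. If $1/w(\theta)$ is the rate attached to the smallest class of a scale that contains $\theta$, then boundedness of (2) expresses adaptation on that scale.

Sharp results on (2) are available for many problems. Let $L(\theta)=\sum_j\theta_j$, and let $\Theta_s$ be the set of vectors in $\mathbb R^d$ with at most $s$ non-zero entries. The minimax risk for $L$ on $\Theta_s$ is of order $\varepsilon^2s^2\log(1+d/s^2)$ [8]. Collier, Comminges, Tsybakov and Verzelen [10] constructed an estimator $\hat L$, independent of $s$, such that for all $d$ above an absolute constant $d_0$,

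$$\sup_{\theta\in\Theta_s}\mathbf E_\theta(\hat L-L(\theta))^2\le C\varepsilon^2s^2\log\big(1+d(\log d)/s^2\big),\qquad s=1,\dots,d.\tag{3}$$

They also proved that this is the optimal adaptive rate.

Such results are studied because (1) is expected to represent density estimation, regression and models with non-Gaussian noise. The classical justification is asymptotic equivalence [2, 20, 21]. For Hölder classes it requires smoothness greater than $1/2$, and it fails without this condition [3]. It does not cover general sparsity classes. When the whole parameter is estimated, the agreement of rates across models can be explained by metric entropy [24], but entropy does not determine the rates for functionals. Gaussian results have therefore been extended one problem at a time: to Poisson means [7], to sparse regression [5], and to non-Gaussian noise [11, 23]. For finite-variance noise, estimators with Gaussian performance are known for the mean vector [17] and for a number of other particular targets.

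This paper gives a general transfer principle. It is non-asymptotic, it holds pointwise in $\theta$, and it makes no assumption on $T$ or on the structure of $\Theta$.

- Section 2 converts every Gaussian estimator into an estimator based on a sample. For densities bounded above and below, it also gives the converse. Upper bounds, lower bounds and the cost of adaptation thus pass from one model to the other.
- Section 3 treats unbounded classes such as $\Theta_s$ under unknown noise. It determines the order of the number of replicates needed for Gaussian noise to be least favorable.

The tools are classical. Behind the proof are Barankin's description of the minimal variance for a given mean function [1], and the common Fock space structure of Gaussian and Poisson variables [13, 15]. Unbiased estimation of polynomials is standard for particular functionals in both models [4, 22]; see [6] for recent work on debiasing smooth functionals. Substituting Gaussian vectors into a multilinear form is the device of [19]. The closest comparisons of experiments that we know are the $\chi^2$ description of the "less noisy" order [18], the comparison of likelihood ratio norms across exponential families [14], and reductions built from signed kernels [16]. To our knowledge, the pointwise comparison of risks given below and its consequences are new.

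## 2. Main results

Let $X_1,X_2,\dots$ be i.i.d. random elements of $\mathbb R^J$. We assume only that, for every finitely supported $v$,

$$\mathbf E\langle v,X_1\rangle=\langle v,\theta\rangle,\qquad \mathbf E\langle v,X_1\rangle^2\le\tau^2\|v\|^2,\tag{4}$$

with a known $\tau$. For finite $J$, this holds as soon as $\tau^2\ge\|\mathrm{Cov}(X_1)\|_{\rm op}+\|\theta\|^2$.

Let $a=(a_{j_1\dots j_k})$ be an array with entries in $\mathbb K$ and $\|a\|^2=\sum\|a_{j_1\dots j_k}\|^2<\infty$. Put

$$a[x^1,\dots,x^k]=\sum_{j_1,\dots,j_k} a_{j_1\dots j_k}\,x^1_{j_1}\cdots x^k_{j_k}.$$

For a finitely supported array, (4) and independence give

$$\mathbf E\|a[X_1,\dots,X_k]\|^2\le\tau^{2k}\|a\|^2.\tag{5}$$

For a general array, the sum is understood as the limit along a fixed sequence of finite truncations $a^{(r)}$ with $\sum_r\|a-a^{(r)}\|<\infty$. By (5), this limit exists almost surely and in $L^2$ under every law satisfying (4), and (5) remains true.

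Now let $\varphi$ be an estimator in model (1) that is square integrable under at least one $\mathbf P_\theta$. Let $F(t)=\mathbf E_t\varphi$ be its mean function. Let $a_k$ be the array of the partial derivatives of order $k$ of $F$ at $0$, with $a_0=F(0)$. Lemma 1 below shows that $\|a_k\|<\infty$. For $\lambda>0$, define

$$\Gamma\varphi(x^1,\dots,x^m)=\sum_{I\subseteq\{1,\dots,m\}}\lambda^{-|I|}\,a_{|I|}[x^i,\ i\in I].\tag{6}$$

For example, $\varphi=\|y\|^2-d\varepsilon^2$ is mapped to $\lambda^{-2}\sum_{i\ne k}\langle x^i,x^k\rangle$. Definition (6) applies equally to discontinuous estimators, such as thresholding followed by Lepski's selection rule. It involves neither $\theta$, nor $T$, nor the law of the sample.

**Theorem 1.** *Assume (4). Let $N$ be a Poisson variable with mean $\lambda\ge\tau^2/\varepsilon^2$, independent of the sample. If $\mathbf E_\theta\|\varphi\|^2<\infty$, then for all $t\in\mathbb K$,*

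$$\mathbf E\,\Gamma\varphi(X_1,\dots,X_N)=\mathbf E_\theta\varphi,\qquad \mathbf E\|\Gamma\varphi(X_1,\dots,X_N)-t\|^2\le\mathbf E_\theta\|\varphi-t\|^2 .$$

Thus the new estimator has the same bias and no larger variance at every $\theta$.

For a sample of fixed size $n$ we use

$$\Gamma_n\varphi=\sum_{m=0}^n\mathbf P(N=m\mid N\le n)\,\Gamma\varphi(X_1,\dots,X_m).$$

Jensen's inequality and Theorem 1 give

$$\mathbf E\|\Gamma_n\varphi-t\|^2\le\kappa\,\mathbf E_\theta\|\varphi-t\|^2,\qquad \kappa=1/\mathbf P(N\le n).\tag{7}$$

For $\lambda=n$ we have $\kappa\le2$, since $n$ is a median of $N$. For $\lambda=n-n^{2/3}$ and $n\ge2$, Chebyshev's inequality gives $\kappa\le(1-n^{-1/3})^{-1}$.

We turn to the density model. Let $\mu$ be a probability measure such that $L^2(\mu)$ has a countable orthonormal basis $(e_j)_{j\in J}$. Let $Z_1,\dots,Z_n$ be i.i.d. with density $f$ with respect to $\mu$. Identify $f$ with its sequence of coefficients $\theta$. Then (1) is the white noise model with drift $f$.

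**Theorem 2.** *Let $0<b\le B$.*

*(i) Take $X_i=(e_j(Z_i))_{j\in J}$ and $\varepsilon^2=B/\lambda$. Then (7) holds for every density $f\le B$.*

*(ii) Take $\varepsilon^2=b/n$. There is a linear map sending each $S\in L^2(\mu^n;\mathbb K)$ to an estimator $\Gamma'S$ in model (1) such that, for every density with $b\le f\le B$ and every $t\in\mathbb K$,*

$$\mathbf E_\theta\,\Gamma'S=\mathbf E\,S(Z_1,\dots,Z_n),\qquad \mathbf E_\theta\|\Gamma'S-t\|^2\le\mathbf E\|S(Z_1,\dots,Z_n)-t\|^2 .$$

Let $R_n^{\rm dens}$ be the analog of (2) in the density model. Taking $t=T(\theta)$ in Theorem 2 gives the following.

**Corollary 1.** *For every class of densities with values in $[b,B]$, every $T$, every $w$ and every $n\ge1$,*

$$R(b/n)\ \le\ R_n^{\rm dens}\ \le\ 2R(B/n).$$

*For $n\ge2$ the upper bound can be replaced by $(1-n^{-1/3})^{-1}R\big(B/(n-n^{2/3})\big)$.*

Suppose in particular that the class shrinks to $f\equiv1$ in sup-norm, however slowly. Then the two models have the same risks, up to a factor $1+o(1)$ in the risk and in the sample size. Since $\mu$ is arbitrary, this covers relative neighborhoods of any density, with no regularity condition. Note that the drift here is $f$, and not $\sqrt f$ as in [20].

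The same holds for regression. Suppose that we observe $n$ i.i.d. pairs $(x_i,Y_i)$, where $x_i$ has the known law $\mu$, $\mathbf E(Y_i\mid x_i)=f(x_i)$ and $\mathrm{Var}(Y_i\mid x_i)\le\sigma^2$. Let $R_n^{\rm reg}$ be the analog of (2), with the supremum taken also over all such conditional laws.

**Corollary 2.** *For every class of functions with $|f|\le M$, every $T$ and every $w$,*

$$R_n^{\rm reg}\le2R\big((\sigma^2+M^2)/n\big).$$

*If $M<\sigma$, then also $R_n^{\rm reg}\ge R\big(\sigma(\sigma-M)/n\big)$.*

High-dimensional linear regression is another instance of (4). Let $f(x)=\langle x,\theta\rangle$, and assume that $\mathbf E\,xx^\top=I_d$, $\mathbf E\langle x,v\rangle^4\le K\|v\|^4$ for all $v$, and $\|\theta\|\le r$. Then $X_i=Y_ix_i$ satisfies (4) with $\tau^2=\sigma^2+Kr^2$. Every Gaussian upper bound, for instance (3), is therefore attained up to a factor 2 with $\varepsilon^2=\tau^2/n$. No relation between $n$, $d$ and $s$ is needed.

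The transfer is not limited to quadratic loss.

**Proposition 1.** *Consider either the map $\Gamma_n$ with the constant $\kappa$ of (7), or the map $\Gamma'$ with $\kappa=1$. To every real-valued estimator $\varphi$ in the original model one can associate an estimator $\tilde\varphi$ in the other model with the following property. At each parameter value at which $\varphi$ is integrable,*

$$\mathbf E\,\ell(\tilde\varphi-t)\le4\kappa\,\mathbf E\,\ell(\varphi-t)$$

*for all $t\in\mathbb R$ and all convex $\ell:\mathbb R\to[0,\infty)$ with $\ell(0)=0$. Likewise, every test has a counterpart whose probabilities of rejection and of acceptance are each at most $4\kappa$ times the original ones, at every parameter value.*

A single estimator thus inherits all moment bounds and all exponential moment bounds. Applied coordinatewise, the proposition covers the losses $\|\cdot\|_q^q$, $q\ge1$, for vector-valued targets. It also applies to tests between arbitrary composite hypotheses, at all confidence levels.

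These results cannot be obtained by simulating one experiment from the other, even if many more observations are allowed.

**Proposition 2.** *For all integers $n,m\ge1$ there is a class of densities on a finite set, with values in $[1/2,3/2]$, for which the following holds. Any Markov kernel applied to $m$ observations produces, for some density in the class, a law at total variation distance at least $1-208/n$ from that of model (1) with $\varepsilon^2=1/n$.*

The proof exhibits a decision problem that separates the two models, so some restriction on the loss is unavoidable. We do not know whether Corollary 1 extends, up to constants, to arbitrary norms as losses. We also make no claim about the cost of computing (6).

## 3. Adaptation to $s$ when the noise distribution is unknown

Condition (4) forces $\|\theta\|\le\tau$, whereas the classes $\Theta_s$ are unbounded. This restriction can be removed when the noise has independent coordinates. Suppose that we observe

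$$y_{ij}=\theta_j+\zeta_{ij},\qquad i=1,\dots,n,\quad j=1,\dots,d.\tag{8}$$

The $\zeta_{ij}$ are independent. For each $j$ they have a common law with mean zero and variance at most $\sigma^2$. These laws are unknown, may depend on $j$, and need not be symmetric. Only the bound $\sigma$ is known.

**Theorem 3.** *For every $\eta\in(0,1]$ there is a constant $C_\eta$ such that the following holds for $n\ge C_\eta\log(2d)$. Let $T:\mathbb R^d\to\mathbb K$ satisfy $\|T(\theta)-T(\theta')\|\le\|\theta-\theta'\|_1$. Let $\varphi$ be any estimator in model (1) with $\varepsilon^2=(1+\eta)\sigma^2/n$. Then there is an estimator $\hat T$ in model (8) such that, for all $\theta\in\mathbb R^d$ and all admissible noise laws,*

$$\mathbf E\|\hat T-T(\theta)\|^2\le(1+\eta)\,\mathbf E_\theta\|\varphi-T(\theta)\|^2+\sigma^2e^{-n/C_\eta}.$$

The Lipschitz condition is used only to control the error on an event of exponentially small probability.

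**Corollary 3.** *Let $n\ge C_\eta\log(2d)$.*

*(i) Let $\Theta$ be a cone, let $w\equiv1$, and let $T$ be positively homogeneous and Lipschitz as above. The minimax risk in model (8), over $\Theta$ and all admissible noise laws, lies between $R(\sigma^2/n)$ and $(1+\eta)^2R(\sigma^2/n)+\sigma^2e^{-n/C_\eta}$.*

*(ii) Take $\eta=1$ and $d\ge d_0$. There is an estimator $\hat T$, depending neither on $s$ nor on the noise laws, such that for all admissible noise laws,*

$$\sup_{\theta\in\Theta_s}\mathbf E(\hat T-L(\theta))^2\le C\,\frac{\sigma^2}{n}\,s^2\log\big(1+d(\log d)/s^2\big),\qquad s=1,\dots,d.$$

The rate in (ii) is the optimal adaptive rate, since Gaussian noise is admissible and the lower bound of [10] applies. Part (i) shows that Gaussian noise is least favorable even at the level of exact constants. It applies to $\|\theta\|_2$ and to $\|\theta\|_1$ on $\Theta_s$. In particular, the logarithmic gain obtained for $\|\theta\|_1$ by Hermite polynomial estimators [4, 9] survives when the noise distribution is unknown.

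The number of replicates in Theorem 3 is of the right order.

**Proposition 3.** *For all $n\ge1$ and $d\ge2$, every estimator $\hat T$ in model (8) satisfies*

$$\sup\mathbf E(\hat T-L(\theta))^2\ge\sigma^2(d^{1/n}-1)/7,$$

*where the supremum is over $\theta\in\Theta_1$ and all admissible noise laws.*

The Gaussian risk on $\Theta_1$ is of order $\sigma^2(\log d)/n$. The ratio of the bound above to this quantity tends to infinity when $n=o(\log d)$.

## 4. Proofs of the upper bounds

### 4.1. Proof of Theorem 1

It suffices to treat real-valued $\varphi$. The general case follows by applying the result to each coordinate in an orthonormal basis of $\mathbb K$ and summing. Since $\Gamma$ is linear and maps each constant to itself, we may also take $t=0$.

**Lemma 1.** *If $\mathbf E_\theta\varphi^2<\infty$, then $\|a_k\|\le C(k,\theta,\varepsilon)(\mathbf E_\theta\varphi^2)^{1/2}$ for every $k\ge0$.*

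*Proof.* The map $t\mapsto d\mathbf P_t/d\mathbf P_\theta$ is smooth with values in $L^2(\mathbf P_\theta)$. Hence $F$ is well defined and can be differentiated under the expectation. For a finitely supported symmetric array $c$ of order $k$, this gives $\langle a_k,c\rangle=\mathbf E_0(\varphi h_c)$. Here $h_c$ is a Hermite polynomial of degree $k$ with $\mathbf E_0h_c^2=k!\,\varepsilon^{-2k}\|c\|^2$. Two applications of the Cauchy–Schwarz inequality yield

$$|\mathbf E_0(\varphi h_c)|\le(\mathbf E_\theta\varphi^2)^{1/2}\,(\mathbf E_0h_c^4)^{1/4}\,\big(\mathbf E_0(d\mathbf P_0/d\mathbf P_\theta)^2\big)^{1/4}.$$

The last expectation equals $\exp(3\|\theta\|^2/\varepsilon^2)$. Gaussian hypercontractivity gives $\mathbf E_0h_c^4\le9^k(\mathbf E_0h_c^2)^2$, see [13, Chapter 5]. As $a_k$ is symmetric, the supremum over $\|c\|\le1$ gives the claim. ∎

We first prove the theorem for exponentials. For finitely supported $u$, let

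$$\varphi_u(y)=\exp\big(\langle u,y\rangle-\varepsilon^2\|u\|^2/2\big).$$

Its mean function is $e^{\langle u,t\rangle}$, so $a_k=u^{\otimes k}$, and (6) becomes

$$\Gamma\varphi_u(X_1,\dots,X_N)=\prod_{i=1}^N\big(1+\langle u,X_i\rangle/\lambda\big).$$

For integrable $h$ we have $\mathbf E\prod_{i\le N}h(X_i)=\exp\{\lambda(\mathbf Eh(X_1)-1)\}$. Therefore $\mathbf E\,\Gamma\varphi_u=e^{\langle u,\theta\rangle}=\mathbf E_\theta\varphi_u$, and

$$\mathbf E(\Gamma\varphi_u\,\Gamma\varphi_v)=\exp\Big(\langle u+v,\theta\rangle+\lambda^{-1}\mathbf E\langle u,X_1\rangle\langle v,X_1\rangle\Big).\tag{9}$$

In the Gaussian model,

$$\mathbf E_\theta(\varphi_u\varphi_v)=\exp\big(\langle u+v,\theta\rangle+\varepsilon^2\langle u,v\rangle\big).\tag{10}$$

Fix $u_1,\dots,u_r$ and define two matrices by

$$A_{kl}=\lambda^{-1}\mathbf E\langle u_k,X_1\rangle\langle u_l,X_1\rangle,\qquad D_{kl}=\varepsilon^2\langle u_k,u_l\rangle-A_{kl}.$$

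The matrix $A$ is positive semidefinite. So is $D$, by (4) and the condition $\lambda\ge\tau^2/\varepsilon^2$. By the Schur product theorem, the matrix with entries

$$e^{A_{kl}}(e^{D_{kl}}-1)=\sum_{p\ge0,\ q\ge1}\frac{A_{kl}^p\,D_{kl}^q}{p!\,q!}$$

is positive semidefinite. For $\varphi=\sum_kc_k\varphi_{u_k}$, formulas (9) and (10) now give

$$\mathbf E_\theta\varphi^2-\mathbf E(\Gamma\varphi)^2=\sum_{k,l}c_ke^{\langle u_k,\theta\rangle}\,c_le^{\langle u_l,\theta\rangle}\,e^{A_{kl}}(e^{D_{kl}}-1)\ge0.\tag{11}$$

Finally, let $\varphi\in L^2(\mathbf P_\theta)$ be arbitrary. Linear combinations of the $\varphi_u$ are dense in this space [13, Chapter 2]. Choose such combinations $\varphi^{(r)}\to\varphi$. By (11), the sequence $\Gamma\varphi^{(r)}$ is Cauchy in $L^2$.

By Lemma 1, for each $k$ the array $a_k$ associated with $\varphi^{(r)}$ converges to the one associated with $\varphi$. Given $N=m$, the sum (6) has finitely many terms, and each converges in $L^2$ by (5). Hence $\Gamma\varphi^{(r)}\to\Gamma\varphi$ in probability, and therefore in $L^2$. The identity for the means and inequality (11) pass to the limit. ∎

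### 4.2. Proofs of Theorem 2(i) and of the upper bound in Corollary 2

Identify a finitely supported sequence $v$ with the function $\sum_jv_je_j$. In the density model,

$$\mathbf E\langle v,X_1\rangle=\int vf\,d\mu=\langle v,\theta\rangle,\qquad \mathbf E\langle v,X_1\rangle^2=\int v^2f\,d\mu\le B\|v\|^2 .$$

Thus (4) holds with $\tau^2=B$.

In the regression model take $X_i=(Y_ie_j(x_i))_{j\in J}$. Then $\mathbf E\langle v,X_1\rangle=\langle v,\theta\rangle$, and

$$\mathbf E\langle v,X_1\rangle^2=\mathbf E\big[v(x_1)^2Y_1^2\big]\le(\sigma^2+M^2)\|v\|^2 .$$

Both claims follow from (7), with $\lambda=n$ for the corollary. ∎

### 4.3. Proof of Proposition 1

Write $\Gamma_*$ for either map. It is linear, it preserves constants, and it commutes with bounded linear operators on $\mathbb K$. It also satisfies $\mathbf E\|\Gamma_*\psi\|^2\le\kappa\,\mathbf E\|\psi\|^2$.

If $\varphi$ is a test, take $\tilde\varphi=\mathbf 1\{\Gamma_*\varphi\ge1/2\}$. For $i\in\{0,1\}$, Markov's inequality gives

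$$\mathbf P(\tilde\varphi\ne i)\le4\,\mathbf E(\Gamma_*\varphi-i)^2\le4\kappa\,\mathbf P(\varphi\ne i).$$

For a real-valued estimator, take $\mathbb K=L^2(\mathbb R)$ and

$$\Psi(a)=\mathbf 1_{(-\infty,a)}-\mathbf 1_{(-\infty,0)}.$$

Since $\|\Psi(a)\|^2=|a|$, the statistic $V=\Gamma_*(\Psi\circ\varphi)$ is well defined. The function $a\mapsto\|V-\Psi(a)\|^2$ is continuous and tends to infinity as $|a|\to\infty$. Let $\tilde\varphi$ be its smallest minimizer, and put $G=V+\mathbf 1_{(-\infty,0)}$.

If $a<\tilde\varphi$, minimality gives $\int_a^{\tilde\varphi}\{(G-1)^2-G^2\}\le0$, that is, $\int_a^{\tilde\varphi}G\ge(\tilde\varphi-a)/2$. By the Cauchy–Schwarz inequality,

$$(\tilde\varphi-a)_+\le4\int_a^\infty G^2 .$$

The restriction of $G$ to $(a,\infty)$ coincides with that of $V-\Psi(a)$. It is therefore the image under $\Gamma_*$ of the restriction of $\Psi(\varphi)-\Psi(a)$, whose squared norm is $(\varphi-a)_+$. Hence

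$$\mathbf E(\tilde\varphi-a)_+\le4\kappa\,\mathbf E(\varphi-a)_+\qquad\text{for all }a\in\mathbb R.$$

The same argument with $1-G$ on $(-\infty,a)$ gives $\mathbf E(a-\tilde\varphi)_+\le4\kappa\,\mathbf E(a-\varphi)_+$.

Every loss $\ell$ in the statement can be written as

$$\ell(x)=\int(x-u)_+\,\nu_1(du)+\int(-x-u)_+\,\nu_2(du),$$

with non-negative measures $\nu_1,\nu_2$ on $[0,\infty)$. Integrating the two inequalities completes the proof. ∎

### 4.4. Proofs of Theorem 3 and of Corollary 3

We may assume that $\varphi$ is square integrable under some $\mathbf P_\theta$, since otherwise there is nothing to prove. Set

$$\gamma=\eta/8,\qquad k=\lceil16/\gamma\rceil,\qquad m=\lfloor\gamma n/k\rfloor,\qquad \rho=\sqrt\gamma\,\sigma/4 .$$

Taking $C_\eta$ large, we have $m\ge10$ and $m\ge\gamma n/(2k)$.

*Localization.* Split the first $mk$ replicates of coordinate $j$ into $m$ blocks of size $k$. Let $z_j$ be a median of the block means, and put $\Delta=\|z-\theta\|_\infty/\rho$. Each block mean has variance at most $\rho^2$. If $|z_j-\theta_j|>t\rho$, then at least $m/2$ block means deviate from $\theta_j$ by more than $t\rho$. Chebyshev's inequality and a union bound give

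$$\mathbf P(\Delta>t)\le d\,(2/t)^m,\qquad t\ge1.$$

Integrating this bound,

$$\mathbf E\big[\Delta^2\mathbf 1\{\Delta>4\}\big]\le d\,2^{-m}\Big(16+\frac{32}{m-2}\Big)\le20\,d\,2^{-m}.\tag{12}$$

*Transfer.* Condition on $z$. At least $(1-\gamma)n$ replicates of each coordinate remain unused. Suppose for the moment that their supply is unlimited.

Let $\lambda_0=(1-2\gamma)n$, and draw $N$ from the Poisson law with mean $\lambda=d\lambda_0$. For each $i\le N$, choose a coordinate $j$ uniformly at random and take a fresh replicate $y$ of it. Let $X_i$ be the vector with $j$th entry $d(y-z_j)$ and all other entries zero.

The $X_i$ are i.i.d. with mean $\theta-z$. If $\Delta\le4$, then $\mathbf E(y-z_j)^2\le(1+\gamma)\sigma^2$. In that case (4) holds for the parameter $\theta-z$ with $\tau^2=d(1+\gamma)\sigma^2$, and

$$\frac{\tau^2}{\lambda}=\frac{1+\gamma}{1-2\gamma}\,\frac{\sigma^2}{n}\le\varepsilon^2 .$$

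Apply Theorem 1 to the estimator $\varphi(z+\cdot)$. When $\Delta\le4$, the resulting statistic $U$ satisfies

$$\mathbf E\big[\|U-T(\theta)\|^2\mid z\big]\le\mathbf E_\theta\|\varphi-T(\theta)\|^2 .$$

The number of replicates requested from each coordinate is Poisson with mean $\lambda_0$. Let $\mathcal A$ be the event that none of these numbers exceeds $(1-\gamma)n$. This event is independent of the data. By the Chernoff bound,

$$\mathbf P(\mathcal A^c)\le d\,e^{-\gamma^2n/2}\le\eta/(1+\eta)$$

for $C_\eta$ large enough. We draw $N$ and the coordinates conditionally on $\mathcal A$. Then $U$ is computable from (8), and its risk bound is multiplied by at most $1/\mathbf P(\mathcal A)\le1+\eta$.

*Projection.* Let $\hat T$ be the projection of $U$ onto the ball with center $T(z)$ and radius $4d\rho$. The Lipschitz condition gives $\|T(\theta)-T(z)\|\le d\rho\Delta$.

If $\Delta\le4$, the ball contains $T(\theta)$, and the projection does not increase the error. If $\Delta>4$, the error is at most $2d\rho\Delta$. By (12),

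$$\mathbf E\|\hat T-T(\theta)\|^2\le(1+\eta)\,\mathbf E_\theta\|\varphi-T(\theta)\|^2+80\,d^3\rho^2\,2^{-m}.$$

Since $m\ge\gamma n/(2k)$ and $n\ge C_\eta\log(2d)$, the last term is at most $\sigma^2e^{-n/C_\eta}$ for $C_\eta$ large enough. Averaging over the auxiliary randomization does not increase the risk. This proves Theorem 3.

For Corollary 3(i), Gaussian noise is admissible and the sample mean is then sufficient, which gives the lower bound. Homogeneity gives $R(c\varepsilon^2)=cR(\varepsilon^2)$ for $c>0$, so the upper bound follows from Theorem 3.

For part (ii), apply Theorem 3 to the estimator $\hat L$ in (3). The remainder term is at most $C\sigma^2/n$. It is absorbed because $s^2\log(1+d(\log d)/s^2)$ is increasing in $s$ and is at least $1$ for $s=1$ and $d\ge3$. ∎

## 5. Proofs of the lower bounds

### 5.1. Proofs of Theorem 2(ii) and of the lower bound in Corollary 2

The white noise model does not depend on the choice of basis, so we may take $e_1\equiv1$. Then $\theta_1=1$.

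Given $y$ from (1) with $\varepsilon^2=b/n$, draw independent standard Gaussian sequences $g^1,\dots,g^n$, with average $\bar g$. Put

$$W^i=y+\sqrt b\,(g^i-\bar g),\qquad i=1,\dots,n.$$

A computation of covariances shows that the $W^i$ are independent, each following (1) with noise variance $b$. Replace the first coordinate of each $W^i$ by $1$.

For finitely supported $v$, the bound $f\ge b$ gives

$$\mathrm{Var}\,v(Z_1)=\min_c\int(v-c)^2f\,d\mu\ge b\sum_{j\ge2}v_j^2 .$$

Consequently,

$$\mathbf E\langle v,W^i\rangle^2=\langle v,\theta\rangle^2+b\sum_{j\ge2}v_j^2\ \le\ \mathbf E\,v(Z_1)^2\ \le\ B\|v\|^2 .\tag{13}$$

Let $a$ be the array of coefficients of $S$ in the basis $e_{j_1}\otimes\cdots\otimes e_{j_n}$ of $L^2(\mu^n)$. Define

$$\Gamma'S=\mathbf E\big(a[W^1,\dots,W^n]\mid y\big).$$

This is well defined by (13) and (5). It maps constants to themselves, because the first coordinates of the $W^i$ equal $1$. By independence,

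$$\mathbf E_\theta\,\Gamma'S=a[\theta,\dots,\theta]=\mathbf E\,S(Z_1,\dots,Z_n).$$

Suppose first that $a$ is finitely supported and real. Let $Q'$ and $Q$ be the second moment matrices of $W^1$ and of $(e_j(Z_1))_j$, restricted to the coordinates involved. By (13), $0\preceq Q'\preceq Q$, and hence $Q'^{\otimes n}\preceq Q^{\otimes n}$. Therefore

$$\mathbf E\,a[W^1,\dots,W^n]^2=\langle a,Q'^{\otimes n}a\rangle\le\langle a,Q^{\otimes n}a\rangle=\mathbf E\,S(Z_1,\dots,Z_n)^2 .$$

Both sides are continuous in $a$ for the $\ell^2$ norm, by (13). The inequality thus extends to all real $S$, and to $\mathbb K$-valued $S$ by summing over coordinates. Apply it to $S-t$ and use Jensen's inequality for the conditional expectation. This proves Theorem 2(ii).

Since $f\ge b$, an estimator with finite risk belongs to $L^2(\mu^n;\mathbb K)$. So the lower bound in Corollary 1 follows as stated.

For Corollary 2, restrict attention to responses $Y\in\{-\sigma,\sigma\}$ with conditional mean $f(x)$. Their conditional variance is at most $\sigma^2$. Relative to the product of $\mu$ and the uniform law on $\{-\sigma,\sigma\}$, the pair $(x,Y)$ has density $1+Yf(x)/\sigma^2$. This density lies between $b=1-M/\sigma$ and $2$.

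Its coefficients on the orthonormal functions $Ye_j(x)/\sigma$ are $\theta_j/\sigma$, and its remaining coefficients do not depend on $f$. The corresponding white noise model with noise variance $b/n$ is thus equivalent to (1) with $\varepsilon^2=\sigma^2b/n$. Theorem 2(ii) gives the bound. ∎

### 5.2. Proof of Proposition 2

Take $d\ge\max(n,64m^2/n)$. Let $\mu$ be uniform on $\{1,\dots,d\}\times\{-1,1\}$, and set

$$f_\omega(j,z)=1+\omega_jz/2,\qquad \omega\in\{-1,1\}^d .$$

The coefficient of $f_\omega$ on the unit vector $\sqrt d\,z\,\mathbf 1\{j=k\}$ is $\omega_k/(2\sqrt d)$.

In the Gaussian model, let $\hat\omega_k$ be the sign of the observation of this coefficient. With $\Phi$ the standard normal distribution function,

$$\mathbf E\,\hat\omega_k\omega_k=2\Phi\big(\tfrac12\sqrt{n/d}\big)-1\ge\tfrac13\sqrt{n/d}.$$

The sum $\langle\hat\omega,\omega\rangle$ has variance at most $d$. By Chebyshev's inequality, it is at least $\sqrt{nd}/4$ with probability at least $1-144/n$.

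Now let $\omega$ be uniformly distributed, and let $\hat\omega\in\{-1,1\}^d$ be any randomized function of $m$ observations. The indices $j$ that occur in the sample contribute at most $m\le\sqrt{nd}/8$ to $\langle\hat\omega,\omega\rangle$. Given the sample and $\hat\omega$, the other $\omega_j$ are independent symmetric signs. Hence $\langle\hat\omega,\omega\rangle\ge\sqrt{nd}/4$ has probability at most $64/n$.

Apply this to the sign estimator computed from the output of the kernel. For some $\omega$, the two probabilities differ by at least $1-208/n$. ∎

### 5.3. Proof of Proposition 3

Put $q=d^{-1/n}$ and $\rho^2=\sigma^2(1-q)/q=\sigma^2(d^{1/n}-1)$.

Under $P_0$, let $\theta=0$, and let each $\zeta_{ij}$ equal $\rho$ with probability $q$ and $-\rho q/(1-q)$ otherwise. This law has mean zero and variance $\sigma^2$.

Under $P_j$, for $j=1,\dots,d$, let $\theta_j=\rho$ be the only non-zero entry of $\theta$. Let the noise vanish in coordinate $j$, and keep the previous noise law in the other coordinates.

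Let $A_j$ be the event that all $n$ observations of coordinate $j$ equal $\rho$. Under $P_0$ these events are independent and have probability $q^n=1/d$. Moreover, $dP_j/dP_0=d\,\mathbf 1_{A_j}$. The mixture $\bar P=d^{-1}\sum_jP_j$ therefore has density $\sum_j\mathbf 1_{A_j}$ with respect to $P_0$, and

$$\int\min(dP_0,d\bar P)=P_0\Big(\bigcup_jA_j\Big)\ge1-e^{-1}.$$

We have $L(\theta)=0$ under $P_0$ and $L(\theta)=\rho$ under every $P_j$. Since $x^2+(x-\rho)^2\ge\rho^2/2$ for all $x$, the maximal risk is at least

$$\frac12\Big(\int\hat T^2\,dP_0+\int(\hat T-\rho)^2\,d\bar P\Big)\ge\frac{\rho^2}{4}(1-e^{-1})\ge\frac{\rho^2}{7}.\qquad∎$$
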